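\documentclass[12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\dv}{\mathrm{dv}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title{Covering surfaces with locally bounded density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
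We consider Schr\"odinger operators on the universal covering space of a closed surface $M$ of genus at least two, with arbitrary smooth periodic metric, potential and magnetic field. We prove that the integrated density of states is locally Lipschitz whenever the magnetic flux is less than $\pi|\chi(M)|$ in absolute value, and that this threshold is sharp. Thus the van Hove divergences of two-dimensional Euclidean crystals never occur in this range. As applications, we obtain a local smoothing estimate with no exceptional energies, and a linear bound on the number of eigenvalues of large finite coverings in short intervals.
\end{abstract}

\section{Introduction}

The density of states of a periodic operator counts the states per fundamental domain in a given range of energies. In Euclidean space, it is computed from the Bloch decomposition, and its singularities are read off from the band functions. If the group of periods is far from abelian, this method is not available, and little is known about how singular the density of states can be. Here we decide when it is locally bounded on universal coverings of closed surfaces of higher genus.

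Let $M$ be a closed, connected, oriented Riemannian surface, $V$ a smooth real function, and $B$ a smooth real two-form on $M$. Lift these to the universal covering space $\tilde M$, choose a real one-form $A$ on $\tilde M$ with $dA=B$, and set
\[
S=(d-iA)^*(d-iA)+V,\qquad \Phi=\int_M B .
\]
For $B=0$, this is the periodic Schr\"odinger operator $\Delta+V$. Denote by $\Pi_I$ the spectral projection of $S$ for a Borel set $I$, and by $F_M$ a relatively compact fundamental domain of the covering. The \textit{density of states measure} of $S$ is
\[
N(I)=\tr(1_{F_M}\Pi_I1_{F_M}).
\]
It is finite on bounded sets. We say that $S$ has \textit{locally bounded density of states} if for every compact interval $I_0$ there is $C>0$ with $N(I)\le C|I|$ for all intervals $I\subset I_0$. Equivalently, the integrated density of states is locally Lipschitz.

If $M$ is a torus and $\Phi=0$, then the spectrum of $S$ is absolutely continuous, by results of Birman--Suslina \cite{BiS} and Morame \cite{Mo}, which build on the method of Thomas \cite{Th}. Nevertheless, the density of states is in general unbounded. As van Hove observed \cite{vH}, saddle points of the band functions produce logarithmic divergences. We refer to \cite{Ku} for a survey.

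The study of other covering groups goes back to Kobayashi--Ono--Sunada \cite{KOS}, who found coverings on which $N$ has atoms. For groups with the Kadison property, Sunada and Br\"uning--Sunada \cite{Su,BrS} showed that the spectrum consists of bands, which may degenerate to points. Ballmann--Mukherjee--Polymerakis \cite{BMP} proved absolute continuity for certain Hadamard manifolds, including the homogeneous ones. In the discrete setting, Nachmias \cite{Na} excluded atoms for regular hyperbolic tilings, and Bordenave \cite{Bo} obtained logarithmic moduli of continuity for classes of invariant operators on groups. To our knowledge, local boundedness was open even for the Laplacian of a general metric on a surface of genus two, and for periodic potentials on the hyperbolic plane. Our main result establishes it without any assumption on the curvature or on the size of the potential.

\begin{theorem}\label{main}
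Suppose that $\chi(M)<0$ and $|\Phi|<\pi|\chi(M)|$. Then $S$ has locally bounded density of states.
\end{theorem}

In particular, this applies to every operator $\Delta+V$ on the universal covering space of a closed surface of negative Euler characteristic. The non-orientable case follows by passing to the orientation covering. The restriction on the flux cannot be relaxed for any metric or any field.

\begin{theorem}\label{sharp}
Suppose that $\chi(M)<0$ and $|\Phi|\ge\pi|\chi(M)|$. Then there exist $V$ and $c>0$ such that $N([0,\varepsilon])\ge c\sqrt\varepsilon$ for all $0<\varepsilon<1$.
\end{theorem}

Since Theorem \ref{main} has no exceptional energies, it yields estimates that remain valid across band edges.

\begin{corollary}\label{smoothing}
Under the assumptions of Theorem \ref{main}, for any compact interval $I$ and any compact $K\subset\tilde M$ there is $C>0$ such that
\[
\int_\R\|e^{-itS}\Pi_If\|^2_{L^2(K)}\,dt\le C\|f\|^2_{L^2(\tilde M)}
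\]
for all $f\in L^2(\tilde M)$. Moreover, the spectrum of $S$ is purely absolutely continuous.
\end{corollary}

\begin{corollary}\label{towers}
Suppose that $\chi(M)<0$, and let $M_j\to M$ be finite Riemannian coverings of degree $d_j$ whose injectivity radii tend to infinity. Denote by $N_j(I)$ the number of eigenvalues in $I$ of the lift of $\Delta+V$ to $M_j$. Then for every compact interval $I_0$ there is $C>0$, independent of the coverings, such that $\limsup_jN_j(I)/d_j\le C|I|$ for all intervals $I\subset I_0$.
\end{corollary}

We prove Theorem \ref{main} by contradiction. If the density of states is unbounded near $\lambda$, then normalized spectral projections converge to an invariant space of solutions of $Su=\lambda u$ which carry no current to infinity. We cut the plane along a randomly placed family of disjoint geodesics, and ask whether prescribed jumps across them can be realized by limits of such solutions. A dimension count shows that this is possible, even in spaces with arbitrarily strong exponential weights, as soon as an a priori estimate holds there. The absence of current provides that estimate, and we arrive at a contradiction with unique continuation.

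Several ingredients have classical models. Large exponential weights are the idea of Thomas \cite{Th}. Weights given by holomorphic Morse functions were used for inverse problems by Bukhgeim \cite{Bu} and Guillarmou--Tzou \cite{GT}, and the gain at their critical points is that of Witten's deformation \cite{Wi}. Our dimension count is a version of the homotopy invariance of Breuer's index \cite{Br}, in the spirit of L\"uck's twisting of $L^2$-invariants \cite{Lu2}.

Section \ref{prelim} collects the facts that we quote. In Section \ref{limits}, we construct the solutions without current. Section \ref{carleman} contains the a priori estimate, and Section \ref{walls} the dimension count. The results stated above are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

From now on $\chi(M)<0$. Let $X$ be the hyperbolic plane of curvature $-1$, with area form $\dv$ and group of orientation preserving isometries $G$. Fix $o\in X$ and write $r(x)=d(o,x)$. By uniformization, $M=\Gamma\backslash X$ for a cocompact lattice $\Gamma<G$, and the metric of $\tilde M$ is the hyperbolic metric multiplied by a $\Gamma$-invariant function $\varrho>0$. Norms and adjoints refer to the hyperbolic metric, except in $L^2(\tilde M)=L^2(X,\varrho\,\dv)$. Inner products are linear in the first argument. The letters $c$ and $C$ denote positive constants which may change from line to line.

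\subsection{Magnetic fields on the hyperbolic plane}

Let $L$ be the trivial Hermitian line bundle over $X$. We call $dA$ the \textit{field} of the connection $d-iA$. Put
\[
b=\frac{\Phi}{2\pi|\chi(M)|},
\]
and fix a connection $\nabla^\circ$ on $L$ with field $b\,\dv$. The assumption of Theorem \ref{main} reads $|b|<1/2$. Since $B-b\,\dv=dA_0$ for a $\Gamma$-invariant form $A_0$, after a gauge transformation we have
\[
S=\varrho^{-1}\nabla^*\nabla+V,\qquad\nabla=\nabla^\circ-iA_0.
\]
Every $g\in G$ lifts to a unitary automorphism of $(L,\nabla^\circ)$, uniquely up to a constant of modulus one. We write $u^g$ for the pull-back of a section $u$ under such a lift, and $\nabla^g=\nabla^\circ-ig^*A_0$ for the pull-back of $\nabla$. The ambiguous constant will play no role. The resulting projective action of $\Gamma$ commutes with $S$. Sobolev norms are defined by means of $\nabla^\circ$. They are equivalent to those defined by $\nabla^g$, uniformly in $g$.

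A metric connection $\nabla$ with field $B$ determines a holomorphic structure $\dbar=\nabla^{0,1}$, and
\begin{equation}\label{BK}
\|\nabla v\|^2=2\|\dbar v\|^2+\int_X|v|^2B
\end{equation}
for compactly supported smooth sections $v$. Solving a Poisson equation on $M$, we find a positive $\Gamma$-invariant multiple of the metric of $L$ for which the Chern connection of $\dbar$ has field $b\,\dv$. We call it the \textit{normalized metric}.

\begin{proposition}[\cite{El,Co}]\label{landau}
Consider a Hermitian line bundle over $X$ with a metric connection $\nabla$ of constant field $b'\dv$. If $b'>1/2$, then $b'$ is an eigenvalue of $\nabla^*\nabla$. If $|b'|\le1/2$, then the spectrum of $\nabla^*\nabla$ is $[1/4+b'^2,\infty)$, and its density of states per unit area at the energy $1/4+b'^2+\nu^2$, $\nu>0$, equals
\[
\frac1{4\pi}\,\frac{\sinh2\pi\nu}{\cosh2\pi\nu+\cos2\pi b'}.
\]
\end{proposition}

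Combining this with (\ref{BK}), we get for a constant field with $|b'|<1/2$ that
\begin{equation}\label{dbar gap}
2\|\dbar v\|^2\ge(1/2-b')^2\|v\|^2.
\end{equation}

\subsection{Rapid decay and non-amenability}

The group $\Gamma$ has the property of rapid decay \cite{Jo,dH}. This means that there are $\kappa\in\mathbb N$ and $C>0$ such that
\begin{equation}\label{RD}
\sum_{\gamma\in\Gamma}|\langle\xi,\eta^\gamma\rangle|^2(1+r(\gamma o))^{-\kappa}\le C\|\xi\|^2\|\eta\|^2
\end{equation}
for all $\xi,\eta\in\ell^2(\Gamma)$, where $\eta^\gamma$ is the translate of $\eta$. Taking norms over the translates of $F_M$, we see that (\ref{RD}) also holds for $\xi,\eta\in L^2(\tilde M)$.

We also need the following result of Polymerakis.

\begin{theorem}[{\cite[Theorem 4.1]{P1}, \cite[Theorem 2.10]{P2}}]\label{neumann}
Let $M_2\to M_1$ be a non-amenable Riemannian covering of a compact manifold with smooth boundary. Then the bottom of the Neumann spectrum of $M_2$ is positive. That is, $\|v\|_{L^2}\le C\|dv\|_{L^2}$ for all $v\in H^1(M_2)$.
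\end{theorem}

Summing over an orthonormal basis extends this inequality to functions with values in a Hilbert space.

\subsection{Dimension of invariant families}

Let a countable group $\Lambda$ act on a standard probability space $(\Omega,\mathbb P)$, preserving the measure. Suppose that it also acts freely, properly and isometrically on a possibly non-connected Riemannian manifold, with fundamental domain $F$, and that this action lifts to a projective unitary action on a Hermitian vector bundle. An \textit{invariant family} is a measurable family $\cA=(\cA_\omega)_{\omega\in\Omega}$ of closed spaces of square-integrable sections with $\cA_{\gamma\omega}=\gamma\cA_\omega$. If $p_\omega$ is the orthogonal projection onto $\cA_\omega$, we set
\[
\dim\cA=\int_\Omega\tr(1_Fp_\omega1_F)\,d\mathbb P(\omega)\in[0,\infty].
\]
This is the von Neumann dimension over the twisted crossed product of $L^\infty(\Omega)$ by $\Lambda$. All our projective actions of $\Lambda$ have the same multiplier. We use the following standard properties (cf.\ \cite{Lu1}).
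\begin{enumerate}[label=(D\arabic*),itemsep=0pt]
\item The dimension is additive under direct sums. It vanishes only if $\cA_\omega=0$ almost surely.
\item If there is a measurable, equivariant family of injective bounded operators $\cA_\omega\to\cB_\omega$, then $\dim\cA\le\dim\cB$.
\item Let $\xi_1,\dots,\xi_n$ be square-integrable sections and $\Omega_0\subset\Omega$ measurable. Let $\cA'_\omega$ consist of the elements of $\cA_\omega$ orthogonal to all $\gamma\xi_i$ with $\gamma^{-1}\omega\in\Omega_0$. Then $\dim(\cA\ominus\cA')\le n\,\mathbb P(\Omega_0)$.
\item If $\sum_j\dim\cA^j<\infty$, then almost surely the projections onto $\cA^j_\omega$ tend to zero strongly.
\end{enumerate}
Here (D2) follows from the polar decomposition, and (D3) from the fact that a cyclic module has dimension at most the trace of the support of its generator. For (D4), note that $\sum_j\|p^j_\omega1_{\gamma F}\|^2_{HS}$ is almost surely finite for every $\gamma$.

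\section{Solutions without current}\label{limits}

In this section and the next two, we assume that $|b|<1/2$ and that the density of states of $S$ is not locally bounded. For sections $u,v$ of $L$, the \textit{current} is the one-form
\[
J(u,v)=u*\overline{\nabla v}-\bar v*\nabla u.
\]
It satisfies $dJ(u,v)=(\bar v\,Su-u\,\overline{Sv})\varrho\,\dv$.

\begin{proposition}\label{wave}
There exist $\lambda\in\R$, a separable Hilbert space $\cH$, a smooth section $e$ of $L^*\otimes\cH$, and a non-zero $\Gamma$-invariant vector space $\cU$ of countable dimension, consisting of solutions of
\[
\nabla^*\nabla u=qu,\qquad q=\varrho(\lambda-V),
\]
with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Each $\nabla^le$, $l\ge0$, is bounded. For some $k\ge1$, the function $\sum_{l\le k}|\nabla^le|$ is bounded away from zero.
\item We have $\int_X|\nabla^lu|^2(1+r)^{-\kappa}<\infty$ for all $u\in\cU$ and $l\ge0$.
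\item For every $u\in\cU$, the $\cH$-valued form
\[
J(u)=u*\nabla e-e*\nabla u
\]
has a primitive $\alpha_u$ with $\int_X|\alpha_u|^2(1+r)^{-\kappa-2}<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
By assumption, there are intervals $I_j$ of positive length in a fixed bounded set such that $\nu_j=N(I_j)$ is positive and $|I_j|/\nu_j\to0$. Since $\nu_j$ is bounded, we may assume that $I_j$ shrinks to a point $\lambda$. Let $\Pi_j(x,y)$ be the kernel of $\Pi_{I_j}$, and set
\[
e_j(x)=\nu_j^{-1/2}\Pi_j(\cdot,x)\in L^2(\tilde M),\qquad K_j(x,y)=\langle e_j(y),e_j(x)\rangle=\nu_j^{-1}\Pi_j(x,y).
\]
For an orthonormal basis $(f_i)$ of the range of $\Pi_{I_j}$, we have
\[
|\nabla^le_j|^2=\nu_j^{-1}\sum_i|\nabla^lf_i|^2\quad\text{and}\quad\sum_i\|S^pf_i\|^2_{L^2(F_M)}\le C_p\nu_j
\]
for all $l,p\ge0$. Interior elliptic estimates and $\Gamma$-invariance give $|\nabla^le_j|\le C_l$ on $X$. Hence a subsequence of $K_j$ converges locally smoothly to a $\Gamma$-invariant, positive definite kernel $K$. It satisfies $\int_{F_M}K(x,x)\varrho\,\dv=1$ and $(S-\lambda)K(\cdot,y)=0$.

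Let $\cH$ be the Hilbert space with reproducing kernel $K$, and put $e(x)=K(\cdot,x)$. Then $e$ is smooth with bounded covariant derivatives. Every $v\in\cH$ satisfies $v(x)=\langle v,e(x)\rangle$ and $Sv=\lambda v$. By strong unique continuation \cite{Ar}, $e$ vanishes to infinite order at no point. The functions $|\nabla^le|$ descend to the compact surface $M$, and (i) follows.

Let $\cU$ be the span of the $K(\cdot,y)$, where $y$ runs through a countable, dense, $\Gamma$-invariant set. Apply (\ref{RD}) with $\xi=e_j(y)$ and with $\eta$ a component of $\nabla^le_j(x)$, and integrate over $x\in F_M$. This yields
\begin{equation}\label{tempered}
\int_X|\nabla^lK_j(\cdot,y)|^2(1+r)^{-\kappa}\le C_l.
\end{equation}
Fatou's lemma proves (ii).

For (iii), use polar coordinates $(r,\theta)$ at $o$. Given $\psi_0\in C^\infty(S^1)$, choose $\psi\in C^\infty(X)$ equal to $\psi_0(\theta)$ for $r\ge1$. Then $\psi$ is bounded and $|d\psi|\le Ce^{-r}$. The sections $u_j=K_j(\cdot,y)$ and $v_j=K_j(\cdot,y')$ lie in the range of $\Pi_{I_j}$, and their squared $L^2$-norms are at most $C/\nu_j$. Taking $\lambda_j\in I_j$ and integrating by parts, we obtain
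\[
\Big|\int_Xd\psi\wedge J(u_j,v_j)\Big|=\Big|\int_X\psi\big(\bar v_j(S-\lambda_j)u_j-u_j\overline{(S-\lambda_j)v_j}\big)\varrho\,\dv\Big|\le C\frac{|I_j|}{\nu_j}\to0.
\]
By (\ref{tempered}) and the decay of $d\psi$, we may pass to the limit on the left. Therefore,
\begin{equation}\label{no current}
\int_Xd\psi\wedge J(u,v)=0\quad\text{for all }u,v\in\cU.
\end{equation}

Fix $u\in\cU$. Since $\langle J(u),v\rangle=J(u,v)$ is closed for every $v\in\cH$, the form $J(u)$ has a primitive $\alpha$. From (i) and (ii), we get
\[
\int_1^\infty\|\partial_r\alpha(r,\cdot)\|^2_{L^2(S^1)}\,e^r(1+r)^{-\kappa}\,dr<\infty.
\]
By the Cauchy--Schwarz inequality, $\alpha(r,\cdot)$ converges in $L^2(S^1;\cH)$ to some $\alpha_\infty$, and
\[
\|\alpha(r,\cdot)-\alpha_\infty\|^2_{L^2(S^1)}\le Ce^{-r}(1+r)^\kappa.
\]
Stokes' theorem turns (\ref{no current}) into $\int_{S^1}\psi_0'\langle\alpha_\infty,v\rangle\,d\theta=0$. Since $\psi_0$ is arbitrary and $\cU$ is dense in $\cH$, the function $\alpha_\infty$ is constant. Then $\alpha_u=\alpha-\alpha_\infty$ satisfies (iii).
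\end{proof}

For $g\in G$, we denote by $e^g$, $q^g$ and $J^g$ the pull-backs of these data, so that $J^g(u)=u*\nabla^ge^g-e^g*\nabla^gu$.

\section{A Carleman estimate}\label{carleman}

In this section we prove a weighted estimate for pairs consisting of an approximate solution $u$ and an approximate primitive of $J^g(u)$. All constants are independent of $g\in G$. The weight comes from an auxiliary surface, chosen so that $e^g$ is bounded away from zero at most of its critical points.

Fix an even integer $m$ with $|b|+k/m<1/2$, and put $\mu=m^2-km$. Let $M'=\Lambda\backslash X$ be the hyperelliptic curve
\[
y^2=x(x^{m^2+3}-1).
\]
Its canonical bundle has degree $m^2$, and its hyperbolic area is $2\pi m^2$. Near the point $p_0=(0,0)$, choose a coordinate $t$ such that $x$ is a constant multiple of $t^2$ and the range of $t$ contains the closed unit disc. The letter $D$ stands for any of the pairwise disjoint lifts of $\{|t|<1\}$ to $X$.

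The field of $\nabla^g$ is bounded together with all its derivatives. Thus, over each $D$, the bundle $(L,\nabla^g)$ has a holomorphic frame whose connection form and logarithmic norm are bounded with all derivatives, uniformly in $D$ and $g$. We use these frames and their duals without further mention.

Let $a$ be a compactly supported, smooth, $L$-valued $(1,0)$-form. On $D$, we write
\[
a=(a_D+r_D)\,dt,
\]
where $r_D$ is the Cauchy transform over $D$ of the $\bar t$-derivative of the coefficient of $a$. Then $a_D$ is holomorphic, and Young's inequality gives
\begin{equation}\label{cauchy}
\|r_D\|_{L^4(D)}\le C\|\dbar a\|_{L^2(D)},\qquad\|a_D\|_{L^2(D)}\le C\big(\|a\|_{L^2(D)}+\|\dbar a\|_{L^2(D)}\big).
\end{equation}
Let $\pi_D$ be the Taylor polynomial of $a_D$ of degree $\mu-1$ at $t=0$.

\begin{lemma}\label{jets}
We have $\|a\|^2\le C\big(\|\dbar a\|^2+\sum_D\|\pi_D\|^2_{L^2(D)}\big)$.
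\end{lemma}

\begin{proof}
The canonical bundle of $M'$ twisted by the divisor $-\mu p_0$ has degree $km$. It therefore carries a metric of constant field $(k/m)\dv$. Lift it to $X$ and tensor with $L$, endowed with the pull-back by $g$ of the normalized metric. The resulting bundle $L'$ has constant field $(b+k/m)\dv$, so (\ref{dbar gap}) applies to it.

Take a cut-off function $\psi(t)$ supported in $\{|t|<1\}$ and equal to one for $|t|\le1/2$, and set
\[
a'=a-\sum_D\psi\,(r_D+\pi_D)\,dt.
\]
On the smaller discs $\{|t|<1/2\}$, the form $a'$ is holomorphic and vanishes to order $\mu$ at the center. Hence it is a smooth, compactly supported section of $L'$. Its original pointwise norm is at most a constant times its norm in $L'$, and the two norms are comparable outside the smaller discs. Thus (\ref{dbar gap}) gives $\|a'\|\le C\|\dbar a'\|$ in the original norms. On $D$, we have
\[
\dbar a'=(1-\psi)\dbar a-(r_D+\pi_D)\,\dbar\psi\wedge dt.
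\]
The assertion now follows from (\ref{cauchy}).
\end{proof}

\begin{lemma}\label{sampling}
There exist $\delta>0$ and a holomorphic function $\varphi$ on $X$ with the following properties. The form $d\varphi$ is $\Lambda$-invariant, the periods of its real part form the group $\Z$, and its zeros are simple and lie in the discs $\{|t|<1/4\}$. Moreover,
\[
\|a\|^2\le C\Big(\|\dbar a\|^2+\sum_D\sum_{p}|a_D(p)|^2\Big)
\]
for all $g$ and $a$, where $p$ runs through the zeros of $d\varphi$ in $D$ with $|e^g(p)|\ge\delta$.
\end{lemma}

\begin{proof}
Let $Q$ be the $m\times m$ grid of points $(j+ij')/(2m)$, where $j,j'$ are odd and $|j|,|j'|<m$. It is contained in the open unit disc, and $Q=-Q$. For $0<\eta<1/4$, there is a holomorphic one-form on $M'$ whose zeros are simple and are precisely the points $t\in\eta Q$. Indeed, take $R(x)\,dx/y$, where $R$ has degree $m^2/2$ and vanishes at the corresponding values of $x$.

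A non-zero real polynomial of degree at most $k$ in two variables has at most $km$ zeros on $Q$. By compactness, such a polynomial of norm one has modulus at least $c$ at $\mu$ points of $Q$. By Proposition \ref{wave}(i), for each $g$ and $D$ there is a unit vector $v\in\cH$ such that the Taylor polynomial of degree $k$ of $\operatorname{Re}\langle e^g,v\rangle$ at $t=0$ has norm at least $c$. Rescaling, we find that
\[
|e^g|\ge c\eta^k-C\eta^{k+1}
\]
at $\mu$ points of $\eta Q\subset D$. For small $\eta$, the right-hand side is a positive number $2\delta$.

Taking real parts identifies the holomorphic one-forms on $M'$ with $H^1(M';\R)$. We may therefore perturb our form so that its real part has rational periods, and then scale it so that these periods form the group $\Z$. Let $\varphi$ be a primitive of its lift. Since $|e^g|$ is uniformly Lipschitz, for a small perturbation each $D$ still contains $\mu$ zeros $t_1,\dots,t_\mu$ with $|t_i|<\eta$ and $|e^g(t_i)|\ge\delta$.

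Let $\ell$ be the polynomial of degree less than $\mu$ interpolating $a_D$ at these points. Hermite's formula reads
\[
a_D(t)=\ell(t)+\prod_i(t-t_i)\cdot\frac1{2\pi i}\oint_{|w|=3/4}\frac{a_D(w)\,dw}{(w-t)\prod_i(w-t_i)}.
\]
For $|t|\le1/2$, the integral is bounded by $C\|a_D\|_{L^2(D)}$. The coefficients of $\prod_i(t-t_i)-t^\mu$ are $O(\eta)$. Consequently,
\[
\|\pi_D\|_{L^2(D)}\le C\eta\|a_D\|_{L^2(D)}+C'\sum_i|a_D(t_i)|,
\]
where $C$ is independent of $\eta$, and $C'$ depends only on $\varphi$. We insert this into Lemma \ref{jets}, whose constant is independent of $\eta$, and use (\ref{cauchy}). If $\eta$ is chosen small enough, the resulting multiple of $\|a\|^2$ is absorbed by the left-hand side.
\end{proof}

We put $h=\operatorname{Re}\varphi$ and $\|v\|_s=\|e^{sh}v\|_{L^2(X)}$. The same norm over $D$ is written $\|v\|_{s,D}$.

\begin{proposition}\label{estimate}
There are $s_0\ge1$ and $C>0$ with the following property. Let $g\in G$ and $s\ge s_0$. Let $u$ be a smooth section of $L$ and $\alpha\colon X\to\cH$ a smooth function, such that $\|u\|_s$, $\|\nabla^gu\|_s$ and $\|\alpha\|_s$ are finite. Set
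\[
f=(\nabla^g)^*\nabla^gu-q^gu,\qquad\beta=d\alpha-J^g(u).
\]
Then $\|u\|_s+\|\nabla^gu\|_s\le Cs(\|f\|_s+\|\beta\|_s)$.
\end{proposition}

\begin{proof}
We omit the superscript $g$. Multiplying by cut-off functions with uniformly bounded derivatives, we reduce to the case where $u$ and $\alpha$ are compactly supported.

Let $v$ be a real, compactly supported Lipschitz function and $w=e^{sh}v$. Since $h$ is harmonic,
\[
\|dv\|_s^2=\|dw\|^2+s^2\|w\,dh\|^2.
\]
Choose a $\Lambda$-invariant vector field $W$ which vanishes at the zeros of $dh$ and has $\diver W\ge1$ near them. The zeros being simple, we have $|W|\le C|dh|$ and $1\le\diver W+C|dh|^2$. Integration by parts gives
\[
\|w\|^2\le C\|w\,dh\|\,\|dw\|+C\|w\,dh\|^2\le Cs^{-1}\|dv\|_s^2
\]
for $s\ge1$. We apply this to $|u|$ and $|\alpha|$. By Kato's inequality and the boundedness of $e$ and $\nabla e$,
\begin{equation}\label{witten}
\|u\|_s\le Cs^{-1/2}\|\nabla u\|_s,\qquad\|\alpha\|_s\le C(\|\nabla u\|_s+\|\beta\|_s).
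\end{equation}

Consider the form $a=e^{s\varphi}\nabla^{1,0}u$. As $\varphi$ is holomorphic, and $q$ and the field are bounded,
\begin{equation}\label{almost holomorphic}
|\dbar a|\le Ce^{sh}(|u|+|f|).
\end{equation}
The same holds for $e^{s\varphi}\overline{\nabla^{0,1}u}$, which has values in the conjugate bundle. Put
\[
E_D=\|\nabla u\|_{s,D}+\|u\|_{s,D}+\|f\|_{s,D}.
\]
On $\{|t|\le1/2\}\subset D$, it follows from (\ref{cauchy}) that
\begin{equation}\label{L4}
\|a_D\|_{C^1}+\|e^{sh}\nabla u\|_{L^4}\le CE_D.
\end{equation}

Let $p\in D$ be a zero of $d\varphi$ with $|e(p)|\ge\delta$. We show that $a_D(p)$ is small. Choose a coordinate $\zeta=x+iy$ centered at $p$ with $\varphi=\varphi(p)+\zeta^2$. Fix a non-negative $\psi\in C_c^\infty(\R)$ with small support and equal to one near zero, and set
\[
\tau=e^{s\varphi(p)}\psi(x)\psi(\sqrt s\,y),\qquad\sigma=\tau e^{-s\varphi}=\psi(x)\psi(\sqrt s\,y)e^{-s\zeta^2}.
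\]
There are finitely many zeros modulo $\Lambda$, so these choices are uniform. Integrals below are taken with respect to $dx\,dy$. Rescaling $\zeta$ by $\sqrt s$ and using that $\int_\R e^{-(x+iy)^2}dx=\sqrt\pi$ for all $y$, we find
\begin{equation}\label{sigma}
s\int\sigma\to\sqrt\pi\int_\R\psi>0,\qquad\|\sigma\|_{L^n}\le Cs^{-1/n},\qquad\|\zeta\sigma\|_{L^n}\le Cs^{-1/2-1/n}
\end{equation}
as $s\to\infty$, for $1\le n\le2$.

On the support of $\partial_x\tau$, we have $h\ge h(p)+c$ for large $s$. Integrating by parts, we obtain
\begin{equation}\label{parts}
\Big|\int\tau\,\partial_xv\Big|\le Cs^{-2}\|v\|_{s,D}
\end{equation}
for scalar or $\cH$-valued $v$. Given a bounded smooth function $\xi$, apply (\ref{parts}) to $v=u\int_0^x\xi(x',y)\,dx'$. This yields
\begin{equation}\label{zero order}
\Big|\int\tau\xi u\Big|\le C\sup|\xi|\Big(\int|\zeta\tau|(|\nabla u|+|u|)+s^{-2}\|u\|_{s,D}\Big).
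\end{equation}
Now $\nabla_xu-\partial_xu$ is a bounded multiple of $u$. The $dx$-component of $d\alpha=J(u)+\beta$ reads
\[
e\,\nabla_yu=\partial_x\alpha+u\,\nabla_ye-\beta(\partial_x).
\]
Moreover, $e=e(p)+O(|\zeta|)$ and $|e(p)|\ge\delta$. Hence (\ref{parts}) and (\ref{zero order}) bound both $\int\tau\nabla_xu$ and $\int\tau\nabla_yu$. Together with (\ref{L4}), (\ref{sigma}) and H\"older's inequality, they give
\begin{align*}
\Big|\int\tau\nabla_\zeta u\Big|&\le C\Big(\int|\zeta\tau|(|\nabla u|+|u|)+s^{-2}(\|u\|_{s,D}+\|\alpha\|_{s,D})+\|\beta\|_{s,D}\Big)\\
&\le C\big(s^{-5/4}E_D+s^{-1}\|u\|_{s,D}+s^{-2}\|\alpha\|_{s,D}+\|\beta\|_{s,D}\big).
\end{align*}
On the other hand, $\tau\nabla_\zeta u=\sigma\,(a_D+r_D)\,dt/d\zeta$. By (\ref{cauchy}), (\ref{L4}) and (\ref{sigma}),
\[
\int\tau\nabla_\zeta u=a_D(p)\frac{dt}{d\zeta}(p)\int\sigma+O(s^{-3/2}E_D)+O\big(s^{-3/4}\|\dbar a\|_{L^2(D)}\big).
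\]
Comparing the two and using (\ref{almost holomorphic}), we get for large $s$ that
\[
|a_D(p)|\le C\big(s^{-1/4}E_D+s^{1/4}(\|u\|_{s,D}+\|f\|_{s,D})+s^{-1}\|\alpha\|_{s,D}+s\|\beta\|_{s,D}\big).
\]

We square, sum over $p$ and $D$, and apply Lemma \ref{sampling}. In view of (\ref{witten}) and (\ref{almost holomorphic}), the outcome is
\[
\|\nabla^{1,0}u\|_s=\|a\|\le Cs^{-1/4}\|\nabla u\|_s+Cs(\|f\|_s+\|\beta\|_s).
\]
Complex conjugation replaces $b$ by $-b$ and preserves $|e|$. So Lemmas \ref{jets} and \ref{sampling} also hold for the conjugate bundle, with the same $\varphi$ if $\eta$ is taken small enough for both. The same bound therefore holds for $\|\nabla^{0,1}u\|_s$. For large $s$, the term $Cs^{-1/4}\|\nabla u\|_s$ is absorbed, and (\ref{witten}) completes the proof.
\end{proof}

\section{Walls in random position}\label{walls}

The class of $dh$ in $H^1(M';\Z)$ is primitive. Hence it is dual to a non-separating, simple closed geodesic \cite[Proposition 6.2]{FM}. We call the lifts $Y$ of this geodesic \textit{walls}, and the components $P$ of their complement \textit{pieces}. Pieces and walls are the vertices and edges of a tree, and $\Lambda$ is transitive on both.

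Each piece has a \textit{height} $n(P)\in\Z$ with $|h-n(P)|\le C$ on $P$. The two pieces $Y_-$ and $Y_+$ adjacent to a wall $Y$ satisfy $n(Y_+)=n(Y_-)+1$. Every piece has infinitely many higher and infinitely many lower neighbors.

Fix $\epsilon_0>0$ so small that the closed $\epsilon_0$-neighborhoods of the walls are disjoint. Let $\hat Y$ and $\hat P$ be the open $\epsilon_0$-neighborhoods of $Y$ and $P$. The closure of $\hat P$ is the universal covering space of a compact surface with smooth boundary and non-abelian free fundamental group. Thus Theorem \ref{neumann} applies to it.

The sections in $\cU$ need not be square-integrable on the pieces. We overcome this by translating them at random.

\begin{lemma}\label{crossing}
Let $o'$ be a point of a piece, and let $w(x)$ be the number of walls separating $x$ from $o'$. For $0<\varepsilon\le1/2$, the mean of $(1-\varepsilon)^w$ over the circle of radius $R$ about $o'$ is at most $Ce^{-c\varepsilon R}$.
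\end{lemma}

\begin{proof}
Every open half-plane contains a wall. Since $\Lambda$ is cocompact on the unit tangent bundle, such a wall can be found within a uniformly bounded distance of any given point on the boundary of the half-plane. Measure arcs at infinity by the angle at $o'$. A geodesic at distance $d$ from $o'$ spans an arc of length comparable to $e^{-d}$. Hence every arc $I$ of length at most $\pi$ contains an arc of length at least $c|I|$ spanned by a wall.

Fix a large integer $p$, and subdivide the circle at infinity repeatedly into $p$ equal arcs. For each arc of generation $i\ge1$, select a wall as above and a child contained in the middle third of the arc of that wall. A ray from $o'$ to the selected child crosses the wall within distance $i\log p+C$. Along a given ray, the walls arising in this way from different generations are distinct. A uniformly chosen ray enters the selected children independently, each with probability $1/p$. The mean in question is therefore at most $(1-\varepsilon/p)^{(R-C)/\log p}$.
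\end{proof}

Let $\Omega$ be the product of $\Gamma\backslash G$, with its invariant probability measure, and the space of independent labels $\ell_Y$, uniformly distributed in $[0,1]$ and indexed by the walls. An element $\gamma\in\Lambda$ acts by $\Gamma g\mapsto\Gamma g\gamma^{-1}$ and by permuting the labels. For $j\ge2$, we call $Y$ \textit{$j$-marked} if $\ell_Y\le j^{-4}$. Let $C_j(P_0)$ be the set of pieces which can be reached from $P_0$ without crossing a $j$-marked wall.

\begin{lemma}\label{cluster}
Let $v\ge0$ be a function with $\int_Xv\,(1+r)^{-\kappa'}<\infty$ for some $\kappa'>0$, and let $P_0$ be a piece. Then for almost all $g\in G$ and almost all labels,
\[
\sum_{j\ge2}j^{-4\kappa'-2}\sum_{P\in C_j(P_0)}\int_{\hat P}v\circ g<\infty.
\]
\end{lemma}

\begin{proof}
Take $o'\in P_0$ and $\varepsilon=j^{-4}$. A point $x$ lies in at most two of the sets $\hat P$, and each such $P$ belongs to $C_j(P_0)$ with probability at most $(1-\varepsilon)^{w(x)-1}$. Fix $g_0\in G$, and let $g$ be the composition of $g_0$ with a uniformly chosen rotation about $o'$, the rotation being applied first. By Lemma \ref{crossing}, the expectation of the inner sum is at most
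\[
C\int_Xv(g_0x)e^{-c\varepsilon d(o',x)}\,\dv(x)\le C(g_0,v)\,\varepsilon^{-\kappa'}.
\]
So the whole sum has finite expectation for every $g_0$, and Fubini's theorem concludes the proof.
\end{proof}

By Lemma \ref{cluster} and Proposition \ref{wave}, for almost every $g$ we have $u^g\in H^1(\hat P)$ and $\alpha_u\circ g\in L^2(\hat P;\cH)$ for all $u\in\cU$ and all $P$. For $\omega\in\Omega$ with first coordinate $\Gamma g$, we may thus define the Hilbert sums
\[
\cV_\omega=\bigoplus_P\overline{\{u^g|_{\hat P}:u\in\cU\}}\subset\bigoplus_PH^1(\hat P),\qquad\cE_\omega=\bigoplus_Y\overline{\{u^g|_{\hat Y}:u\in\cU\}}\subset\bigoplus_YH^1(\hat Y).
\]
They do not depend on the representative $g$, because $\cU$ is $\Gamma$-invariant. Through the embedding $v\mapsto(v,\nabla^\circ v)$, they are invariant families over the disjoint unions of the $\hat P$ and of the $\hat Y$. We have bounded equivariant operators $T_\pm,T_z\colon\cV_\omega\to\cE_\omega$, given by
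\[
(T_\pm U)_Y=U_{Y_\pm}|_{\hat Y},\qquad T_z=T_+-zT_-\quad(z\in\mathbb C).
\]

\begin{proposition}\label{dense}
Almost surely, $T_1\cV_\omega$ is dense in $\cE_\omega$.
\end{proposition}

\begin{proof}
Let $\cN$ be the orthogonal complement of $T_1\cV$ in $\cE$. Choose a rectangle $F$ in Fermi coordinates which is a fundamental domain for $\Lambda$ on the union of the $\hat Y$. In a smooth frame over $\bar F$, let $Z_j$ be the space of polynomials of degree at most $j$ in each variable. By Jackson's theorem,
\begin{equation}\label{jackson}
\operatorname{dist}_{H^1(F)}(v,Z_j)\le C_lj^{-l}\|v\|_{H^{l+1}(F)}
\end{equation}
for every $l$. Let $\cN^j_\omega$ consist of the elements of $\cN_\omega$ whose restriction to $\gamma F$ is orthogonal to $\gamma Z_j$ in $H^1(\gamma F)$, whenever $\gamma F$ lies along a $j$-marked wall. By (D3),
\[
\dim(\cN\ominus\cN^j)\le(j+1)^2j^{-4}.
\]
By (D4), almost surely every $\xi\in\cN_\omega$ is the limit of its projections $\xi^j$ onto $\cN^j_\omega$.

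Fix a wall $Y$ and $u\in\cU$. Put $l=2\kappa+1$ and
\[
m_j=\sum_{P\in C_j(Y_+)}\|u^g\|^2_{H^{l+1}(\hat P)}.
\]
By Proposition \ref{wave}(ii) and Lemma \ref{cluster}, almost surely all $m_j$ are finite and $j^{-2l}m_j\to0$. Let $U^j\in\cV_\omega$ be equal to $u^g$ on the pieces of $C_j(Y_+)$ which lie on the same side of $Y$ as $Y_+$, and zero on all others. The component of $T_1U^j$ at $Y$ is $u^g$. Its other non-zero components are $\pm u^g$, and they occur at $j$-marked walls adjacent to $C_j(Y_+)$. Since $\xi^j\perp T_1U^j$, we deduce from (\ref{jackson}) that
\[
|\langle\xi^j_Y,u^g\rangle_{H^1(\hat Y)}|\le C\|\xi\|\,j^{-l}\sqrt{m_j}\to0.
\]
Thus $\xi_Y\perp u^g$. There are countably many walls, and $\cU$ has a countable basis, so $\cN_\omega=0$ almost surely.
\end{proof}

The next statement is where the absence of current enters. Set $z_0=e^{s_0}$.

\begin{proposition}\label{apriori}
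There is $C>0$ such that almost surely the following holds. If $|z|\ge z_0$ and $U,U'\in\cV_\omega$ satisfy $T_zU=T_-U'$, then
\[
\|U\|\le C|z|^C\|U'\|.
\]
In particular, $T_z$ is injective on $\cV_\omega$.
\end{proposition}

\begin{proof}
If $v=u^g|_{\hat P}$ with $u\in\cU$, then $J^g(v)$ has the square-integrable primitive $\alpha_u\circ g$. By Theorem \ref{neumann}, its norm in $H^1(\hat P;\cH)$ is at most $C\|v\|_{H^1(\hat P)}$. By continuity, every component $v$ of an element of $\cV_\omega$ admits a primitive $\alpha(v)$ of $J^g(v)$ with the same bound. Such a $v$ solves $(\nabla^g)^*\nabla^gv=q^gv$, so both $v$ and $\alpha(v)$ are smooth.

Write $|z|=e^s$, $u_P=z^{-n(P)}U_P$ and $\alpha_P=\alpha(u_P)$. On each $\hat Y$,
\begin{equation}\label{jumps}
u_{Y_+}-u_{Y_-}=z^{-n(Y_+)}U'_{Y_-},\qquad\alpha_{Y_+}-\alpha_{Y_-}=z^{-n(Y_+)}\alpha(U'_{Y_-}).
\end{equation}
The first identity is the assumption. The two sides of the second have the same differential and are square-integrable on $\hat Y$, which is connected and has infinite area.

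Let $(\psi_P)$ be a $\Lambda$-invariant smooth partition of unity subordinate to $(\hat P)$, and put
\[
u=\sum_P\psi_Pu_P,\qquad\alpha=\sum_P\psi_P\alpha_P.
\]
Since $|h-n(P)|\le C$ on $\hat P$, the norms $\|u\|_s$, $\|\nabla^gu\|_s$ and $\|\alpha\|_s$ are finite. The errors $f$ and $\beta$ of Proposition \ref{estimate} vanish outside the collars $\hat Y$. On $\hat Y$, they are pointwise bounded by a constant times
\[
|u_{Y_+}-u_{Y_-}|+|\nabla^g(u_{Y_+}-u_{Y_-})|+|\alpha_{Y_+}-\alpha_{Y_-}|.
\]
Hence (\ref{jumps}) gives $\|f\|_s+\|\beta\|_s\le Ce^{Cs}\|U'\|$. Proposition \ref{estimate} then gives a bound of the same form for $\|u\|_s+\|\nabla^gu\|_s$. Finally, $u_P-u$ vanishes outside the collars, and on a collar it is a cut-off function times the first jump in (\ref{jumps}), up to sign. This proves the estimate for $U$.
\end{proof}

\begin{proposition}\label{solvable}
Almost surely, $T_-\cV_\omega\subset T_{z_0}\cV_\omega$.
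\end{proposition}

\begin{proof}
Let $1\le z\le z_0$ and $U\in\cV_\omega$. Caccioppoli's inequality bounds $\|U_P\|_{H^1(P)}$ by $C\|U_P\|_{L^2(\hat P)}$. The rest of $\hat P$ consists of half-collars contained in neighboring pieces $P'$. There $U_P$ is a linear combination, with bounded coefficients, of $U_{P'}$ and a component of $T_zU$. Therefore,
\[
\|U\|^2\le C\Big(\|T_zU\|^2+\sum_P\|U_P\|^2_{L^2(\hat P)}\Big).
\]

Let $F$ be a bounded Lipschitz fundamental domain for $\Lambda$ on the disjoint union of the $\hat P$. By Rellich's theorem, there are finitely many bounded functionals on $H^1(F)$ on whose common kernel $C\|v\|^2_{L^2(F)}\le\frac12\|v\|^2_{H^1(F)}$. Imposing all their $\Lambda$-translates, we obtain an invariant family $\cV'\subset\cV$ such that
\begin{equation}\label{below}
\|U\|\le C\|T_zU\|\quad\text{for all }U\in\cV'_\omega\text{ and }1\le z\le z_0.
\end{equation}
By (D3), the number $d=\dim(\cV\ominus\cV')$ is finite.

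The spaces $T_z\cV'_\omega$ are closed by (\ref{below}). Put $\cC(z)=\cE\ominus T_z\cV'$. If $U\in\cV'_\omega$ and $\xi=T_{z'}U$ lies in $\cC(z)_\omega$, then
\[
\|\xi\|^2=\langle(T_{z'}-T_z)U,\xi\rangle\le C|z-z'|\,\|\xi\|^2.
\]
So the orthogonal projection $\cC(z)\to\cC(z')$ is injective when $|z-z'|$ is small. By (D2) and symmetry, $\dim\cC(z)$ is constant on $[1,z_0]$. The adjoint of $T_1\colon\cV_\omega\to\cE_\omega$ is injective by Proposition \ref{dense}, and it maps $\cC(1)$ into $\cV\ominus\cV'$. Hence
\[
\dim\cC(z_0)=\dim\cC(1)\le d.
\]

Let $\cW_\omega$ be the space of $U'\in\cV_\omega$ with $T_-U'\in T_{z_0}\cV_\omega$. It is closed by Proposition \ref{apriori}. Being the projection to the second factor of the kernel of $(U,U')\mapsto T_{z_0}U-T_-U'$, it forms an invariant family. Consider the map
\[
(\cV\ominus\cV')\oplus(\cV\ominus\cW)\to\cC(z_0)
\]
sending $(U,U')$ to the orthogonal projection of $T_{z_0}U-T_-U'$. If this projection vanishes, then $T_{z_0}U-T_-U'\in T_{z_0}\cV'_\omega$. Thus $U'\in\cW_\omega$, so $U'=0$. The injectivity of $T_{z_0}$ then gives $U\in\cV'_\omega$, so $U=0$. By (D1) and (D2),
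\[
d+\dim(\cV\ominus\cW)\le d.
\]
Since $d$ is finite, $\cW_\omega=\cV_\omega$ almost surely.
\end{proof}

\section{Bounds for the density of states}\label{proofs}

\noindent\emph{Proof of Theorem \ref{main}:}
Suppose that the density of states is not locally bounded. Fix $\omega$, with first coordinate $\Gamma g$, for which Propositions \ref{apriori} and \ref{solvable} hold.

For $|z|\ge z_0$, there is at most one operator $R(z)$ on $\cV_\omega$ with $T_zR(z)=T_-$. If it exists, then $\|R(z)\|\le C|z|^C$. We know that $R(z_0)$ exists. Whenever $R(z)$ exists, we have $T_{z'}=T_z(1-(z'-z)R(z))$, so that
\[
R(z')=\big(1-(z'-z)R(z)\big)^{-1}R(z)
\]
exists for $z'$ in a disc about $z$ whose radius is locally bounded from below. It follows that $R(z)$ exists and is holomorphic on all of $\{|z|>z_0\}$.

Let $P_0$ be a piece of height zero and let $0\ne u\in\cU$. Let $U'\in\cV_\omega$ be equal to $u^g$ on $\hat P_0$ and zero on all other pieces, and set
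\[
u_P(z)=z^{1-n(P)}(R(z)U')_P.
\]
The equation $T_zR(z)U'=T_-U'$ says that, on each $\hat Y$,
\begin{equation}\label{final jumps}
u_{Y_+}(z)-u_{Y_-}(z)=\begin{cases}u^g&\text{if }Y_-=P_0,\\0&\text{otherwise.}\end{cases}
\end{equation}
The right-hand side does not involve $z$. If $|z'|=|z|$, the family $(z'^{\,n(P)-1}u_P(z))_P$ therefore belongs to $\cV_\omega$ and is mapped to $T_-U'$ by $T_{z'}$. By injectivity, $u_P(z')=u_P(z)$. A holomorphic function that is constant on circles is constant, so $u_P=u_P(z)$ does not depend on $z$. Consequently,
\[
|z|^{n(P)-1}\|u_P\|_{H^1(\hat P)}\le C|z|^C\|U'\|
\]
for all $|z|>z_0$. Letting $|z|\to\infty$, we see that $u_P=0$ whenever $n(P)$ is sufficiently large.

By (\ref{final jumps}) and unique continuation, the vanishing of $u_P$ propagates across every wall $Y$ with $Y_-\ne P_0$. From any piece other than $P_0$, one can climb to arbitrarily large heights while avoiding $P_0$. From $P_0$, one can do so after first passing to a lower neighbor. Hence all $u_P$ vanish. By (\ref{final jumps}), $u^g$ vanishes on a collar, and so $u=0$. This is a contradiction. \qed\medskip

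\noindent\emph{Proof of Theorem \ref{sharp}:}
After complex conjugation, we may assume that $b\ge1/2$. Define $V$ by $B=-V\varrho\,\dv$. By (\ref{BK}), the quadratic form of $S$ is $2\|\dbar v\|^2$.

Let $S_0$ be the operator $2\dbar^*\dbar$ formed with the hyperbolic metric on $X$ and the normalized metric on $L$, and let $N_0$ be its density of states measure. The Rayleigh quotients of $S$ and $S_0$ are comparable. Now $N([0,\varepsilon])$ is the supremum of the von Neumann dimensions of the closed $\Gamma$-invariant subspaces on which the Rayleigh quotient is at most $\varepsilon$ (cf.\ \cite[Section 2.1]{Lu1}). Therefore,
\[
N([0,\varepsilon])\ge N_0([0,c\varepsilon]).
\]
By (\ref{BK}), $S_0+b$ is the operator of Proposition \ref{landau} with $b'=b$. If $b>1/2$, then $N_0$ has an atom at zero. If $b=1/2$, then its density at $E>0$ is a positive multiple of $\coth(\pi\sqrt E)$. In both cases, $N([0,\varepsilon])\ge c\sqrt\varepsilon$ for $0<\varepsilon<1$. \qed\medskip

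\noindent\emph{Proof of Corollary \ref{smoothing}:}
Finitely many translates of $F_M$ cover $K$. For any interval $I'$, Theorem \ref{main} gives
\[
\|1_K\Pi_I\Pi_{I'}\|^2\le\tr(1_K\Pi_{I\cap I'}1_K)\le CN(I\cap I')\le C|I'|.
\]
By Kato's criterion \cite[Theorem XIII.25]{RS}, this bound is equivalent to the asserted estimate. If a Borel set $Z\subset\R$ has Lebesgue measure zero, then $N(Z)=0$, so $\Pi_Z1_{F_M}=0$. By $\Gamma$-invariance, $\Pi_Z=0$. \qed\medskip

\noindent\emph{Proof of Corollary \ref{towers}:}
Since the injectivity radii tend to infinity, the normalized heat traces on $M_j$ converge to the Laplace transform of $N$. Hence $N_j/d_j$ converges vaguely to $N$ (cf.\ \cite{Do}). Thus $\limsup_jN_j(I)/d_j\le N(\bar I)$, and Theorem \ref{main} applies. \qed

\begin{thebibliography}{99}
\small

\bibitem{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957).

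\bibitem{BMP} W. Ballmann, M. Mukherjee and P. Polymerakis, \emph{On the spectrum of certain Hadamard manifolds}, SIGMA 19 (2023).

\bibitem{BiS} M. Sh. Birman and T. A. Suslina, \emph{The two-dimensional periodic magnetic Hamiltonian is absolutely continuous}, St. Petersburg Math. J. 9 (1998).

\bibitem{Bo} C. Bordenave, \emph{Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.

\bibitem{Br} M. Breuer, \emph{Fredholm theories in von Neumann algebras I, II}, Math. Ann. 178 (1968) and 180 (1969).

\bibitem{BrS} J. Br\"uning and T. Sunada, \emph{On the spectrum of periodic elliptic operators}, Nagoya Math. J. 126 (1992).

\bibitem{Bu} A. L. Bukhgeim, \emph{Recovering a potential from Cauchy data in the two-dimensional case}, J. Inverse Ill-Posed Probl. 16 (2008).

\bibitem{Co} A. Comtet, \emph{On the Landau levels on the hyperbolic plane}, Ann. Physics 173 (1987).

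\bibitem{Do} H. Donnelly, \emph{On the spectrum of towers}, Proc. Amer. Math. Soc. 87 (1983).

\bibitem{El} J. Elstrodt, \emph{Die Resolvente zum Eigenwertproblem der automorphen Formen in der hyperbolischen Ebene I}, Math. Ann. 203 (1973).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{GT} C. Guillarmou and L. Tzou, \emph{Calder\'on inverse problem with partial data on Riemann surfaces}, Duke Math. J. 158 (2011).

\bibitem{dH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

\bibitem{vH} L. van Hove, \emph{The occurrence of singularities in the elastic frequency distribution of a crystal}, Phys. Rev. 89 (1953).

\bibitem{Jo} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).

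\bibitem{KOS} T. Kobayashi, K. Ono and T. Sunada, \emph{Periodic Schr\"odinger operators on a manifold}, Forum Math. 1 (1989).

\bibitem{Ku} P. Kuchment, \emph{An overview of periodic elliptic operators}, Bull. Amer. Math. Soc. 53 (2016).

\bibitem{Lu1} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Lu2} W. L\"uck, \emph{Twisting $L^2$-invariants with finite-dimensional representations}, J. Topol. Anal. 10 (2018).

\bibitem{Mo} A. Morame, \emph{Absence of singular spectrum for a perturbation of a two-dimensional Laplace--Beltrami operator with periodic electromagnetic potential}, J. Phys. A 31 (1998).

\bibitem{Na} A. Nachmias, \emph{Regular hyperbolic tilings have no $\ell^2$ eigenfunctions}, arXiv:2609.11857.

\bibitem{P1} P. Polymerakis, \emph{Coverings preserving the bottom of the spectrum}, preprint.

\bibitem{P2} P. Polymerakis, \emph{Normal covering spaces with maximal bottom of spectrum}, arXiv preprint, 2021.

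\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics IV}, Academic Press, 1978.

\bibitem{Su} T. Sunada, \emph{Group $C^*$-algebras and the spectrum of a periodic Schr\"odinger operator on a manifold}, Canad. J. Math. 44 (1992).

\bibitem{Th} L. E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973).

\bibitem{Wi} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

\end{thebibliography}

\end{document}
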